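\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\CAT}{\mathrm{CAT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The Dirichlet problem at infinity]{A solution of the Dirichlet problem at infinity for harmonic maps of the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Dirichlet problem at infinity, with merely continuous data, for harmonic maps defined on the hyperbolic plane. Let $X$ be a proper $\CAT(-1)$ space, for instance a Hadamard manifold of curvature at most $-1$. We show that every nonconstant continuous loop in $\partial X$ is the boundary value of a harmonic map $\HH^2\to X$, and in fact of infinitely many. The same holds on every convex cocompact hyperbolic surface, for data which are nonconstant on each circle at infinity. If $X$ is a pinched Hadamard manifold, this condition on the data is also necessary.
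\end{abstract}

\maketitle

\section{Introduction}

Let $\D:=\{z\in\C:|z|<1\}$ be the disc model of the hyperbolic plane $\HH^2$. Let $X$ be a proper $\CAT(-1)$ space, with ideal boundary $\partial X$ and compactification $\overline X=X\cup\partial X$. The main examples are the {\sl pinched Hadamard manifolds}, that is, the complete simply connected Riemannian manifolds whose sectional curvature lies in an interval $[-b^2,-1]$.

The Dirichlet problem at infinity for harmonic maps goes back to P. Li and L.-F. Tam \cite{LT1,LT2,LT3} and to K. Akutagawa \cite{Ak}. It is formulated for continuous data in, {\sl e.g.}, \cite{Do}. For maps of the hyperbolic plane it reads as follows.

\begin{problem}\label{problem}
For which continuous maps $h:\partial\D\to\partial X$ is there a harmonic map $u:\D\to X$ that extends continuously to $\overline\D\to\overline X$ with boundary value $h$?
\end{problem}

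Note that the parametrization of the loop is prescribed, and not only its image. The loop may cross or retrace itself, fill an open set, or be constant on an arc.

For $X=\HH^n$, Li and Tam found a solution when $h$ is $C^1$ with nowhere vanishing derivative. Donnelly \cite{Do} treated regular data for the other rank one symmetric spaces, and Duc and Truong \cite{DT} obtained approximate solutions for H\"older data. Markovi\'c \cite{Ma} proved Schoen's conjecture, which covers the quasisymmetric homeomorphisms of $\partial\HH^2$. Benoist and Hulin \cite{BH1,BH2,BH3} solved the problem for boundary values of quasi-isometric embeddings into pinched Hadamard manifolds. Their theorem was extended to singular targets by Sidler and Wenger \cite{SW}, and to larger classes of coarsely Lipschitz maps by To\v si\'c \cite{To} and by Riestenberg and Smillie \cite{RS}. These last results give harmonic maps at bounded distance from a coarsely Lipschitz map, and for general $h$ no solution has this property (see Remark \ref{not-lipschitz}).

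The recent preprint \cite{Circle} shows that every homeomorphism of the circle, and more generally every continuous weakly monotone map of degree $\pm1$, is the boundary value of a harmonic diffeomorphism of $\HH^2$. This answers Problem \ref{problem} for those data when $X=\HH^2$.

Here we remove the restrictions on both the data and the target. We also allow the source to be the interior $S$ of any compact connected Riemann surface $\overline S$ with nonempty boundary. In other words, $S$ is a noncompact convex cocompact hyperbolic surface, and $\partial S$ is its boundary at infinity.

\begin{theorem}\label{main-intro}
Let $X$ be a proper $\CAT(-1)$ space and let $h:\partial S\to\partial X$ be continuous. Then
\begin{enumerate}
\item if $h$ is nonconstant on each component of $\partial S$, there is a harmonic map $u:S\to X$ which extends continuously to $\overline S$ with boundary value $h$;
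\item in that case there are infinitely many such maps, no two of them at bounded distance from each other;
\item if $X$ is a pinched Hadamard manifold and $h$ is constant on some component of $\partial S$, there is no such map.
\end{enumerate}
\end{theorem}

Harmonic maps into a singular space are understood in the sense of Korevaar and Schoen (see Section \ref{preli}). Taking $S=\D$ we get a complete answer to Problem \ref{problem} for pinched Hadamard manifolds: {\sl a solution exists if and only if $h$ is not constant}. To our knowledge this is new already for $X=\HH^2$, and for parametrized Jordan curves in $\partial\HH^3$.

The proof builds the source together with the map. We inscribe an ideal triangulation in the loop and replace each of its edges by a wide Euclidean strip. This gives a flat surface $\Sigma$, and a map $\Sigma\to X$ which collapses each strip onto its edge. We show that this map is close to a harmonic one whatever the heights of the strips are, as long as they are large. We then choose the heights so that $\Sigma$ is conformally a disc, with the required boundary correspondence.

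Several ideas come from earlier work. The collapsing picture for harmonic maps with large Hopf differential is due to Wolf \cite{Wo}, Minsky \cite{Mi}, and Han, Tam, Treibergs and Wan \cite{HTTW}. Gupta and Sau \cite{GS} constructed harmonic maps $\C\to\HH^3$ at bounded distance from pleated planes with finitely many ideal vertices, and Collin and Rosenberg \cite{CR} used an infinite process of adding ideal vertices. Our a priori estimate follows the scheme of \cite{Ma,BH1,BH2}, where one examines a point at which the distance to the model map is largest. Building a uniformly quasiconformal model along a tree and then straightening it is in the spirit of Bishop \cite{Bi}. The argument relies on conformal invariance, and we make no claim about sources of higher dimension.

The paper is arranged as follows. Section \ref{loops} constructs the inscribed triangulation and bounds its shears. Section \ref{preli} lists the known results that we use.

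In Proposition \ref{shadow} we find a harmonic map near the collapsing map. The errors at the seams between strips decay exponentially, and they are outweighed by a definite gain at each cone point of $\Sigma$.

In Proposition \ref{uniformize} we prescribe the boundary correspondence of $\Sigma$. The main point is that orthogonal coordinates can change the parametrization of a circle almost arbitrarily within a collar as thin as we like, and that any orthogonal coordinates can be imitated by strips with bounded distortion.

Section \ref{final} puts these results together and proves Theorem \ref{main-intro}.

\section{Geometry of loops at infinity}\label{loops}

Throughout the paper $(X,d)$ is a proper $\CAT(-1)$ space with a base point $o$. The Gromov product is
\[
(p|q)_w:=\tfrac12\big(d(p,w)+d(q,w)-d(p,q)\big).
\]
It is $1$-Lipschitz in each variable, and $d(p,w)-d(p,q)\le(p|q)_w\le d(p,w)$. The following facts are standard, see \cite{BrH,Bo}. There is an absolute constant $c_0$ such that
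\begin{equation}\label{hyp}
(p|q)_w\ge\min\{(p|r)_w,(r|q)_w\}-c_0,\qquad p,q,r,w\in X.
\end{equation}
The Gromov product extends to $\partial X$, and $d_\infty(\xi,\eta):=e^{-(\xi|\eta)_o}$ is a distance inducing the topology of $\partial X$. Two distinct points $\xi,\eta\in\partial X$ are joined by a unique geodesic line, which passes within $(\xi|\eta)_o+c_0$ of $o$. If both ends of a sequence of lines tend to $\xi\in\partial X$, then so does any sequence of points chosen on these lines. If $p_j\to\xi\in\partial X$ and $d(p_j,q_j)$ is bounded, then $q_j\to\xi$.

A point on a side of an ideal triangle divides that side into two rays, each pointing to a vertex.

\begin{lemma}\label{triangle}
On each side of an ideal triangle of $X$ with distinct vertices one can mark a point so that the six resulting rays, parametrized by arc length, have the following properties.
\begin{enumerate}
\item If $\alpha,\beta$ point to the same vertex, then $d(\alpha(x),\beta(x))\le e^{-x}$ for all $x\ge0$. In particular the marked points are within distance $1$ of each other.
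\item If $q,q'$ lie on rays pointing to different vertices and $w$ is a marked point, then $(q|q')_w\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a triangle in $\HH^2$ and mark the points where the inscribed circle touches the sides. The radius $r$ of this circle satisfies $\tanh r\le1/2$. If a vertex has angle $\vartheta$ and lies at distance $\ell$ from the two adjacent marked points, then $\tanh r=\sinh\ell\,\tan(\vartheta/2)$. So the two points of the adjacent sides at distance $\ell-x$ from the vertex are at a distance $d'$ from each other with
\[
\sinh(d'/2)=\sinh(\ell-x)\sin(\vartheta/2)\le e^{-x}/2 .
\]
Hence $d'\le e^{-x}$. By comparison the same bound holds for triangles in $X$.

Now let the vertices tend to three distinct points of $\partial X$. The sides converge to the sides of the ideal triangle. The marked points stay bounded, because a limit in $\partial X$ would be an end of all three sides. Passing to a subsequence we get (1).

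For (2), consider the side joining the two vertices in question. By (1), the points $q,q'$ are within $1$ of two points of this side which have its marked point between them, and $w$ is within $1$ of that marked point.
\end{proof}

We identify $\T:=\R/\Z$ with $\partial\D$ by $t\mapsto e^{2\pi it}$. A {\sl monotone map} is a continuous nondecreasing function $\kappa:\R\to\R$ with $\kappa(t+1)=\kappa(t)+1$. We use the same letter for the induced map of $\T$.

A {\sl dyadic arc of generation $k=k(I)\ge1$} is an arc
\[
I=[a_I,b_I]=[j2^{-k},(j+1)2^{-k}]\subset\T .
\]
We write $|I|=2^{-k}$ for its length, $m_I$ for its midpoint, and $I':=[a_I,m_I]$, $I'':=[m_I,b_I]$ for its halves. If $k(I)\ge2$, then $\hat I$ is the arc of which $I$ is a half. The arcs of generation one are $I_1:=[0,1/2]$ and $I_2:=[1/2,1]$.

\begin{definition}\label{admissible}
A continuous loop $g:\T\to\partial X$ is {\sl admissible} if $g(a_I)\ne g(b_I)$ for every dyadic arc $I$. In that case let $\gamma_I:\R\to X$ be the unit speed line from $g(a_I)$ to $g(b_I)$, and let $T_I$ be the ideal triangle with sides $\gamma_I,\gamma_{I'},\gamma_{I''}$, marked as in Lemma \ref{triangle}. We choose the parametrizations so that $\gamma_{I_2}(x)=\gamma_{I_1}(-x)$, and so that $\gamma_{I'}(0)$ and $\gamma_{I''}(0)$ are the marked points of $T_I$ on these two sides. The third marked point of $T_I$ is $\gamma_I(s_I)$ for some $s_I\in\R$. The numbers $s_I$ are the {\sl shears} of $g$.
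\end{definition}

\begin{lemma}\label{inscribe}
Let $h:\T\to\partial X$ be continuous and nonconstant. Then $h=g\circ\kappa$, where $\kappa$ is a monotone map and $g$ is an admissible loop whose shears satisfy $|s_I|\le A\,k(I)$ for some $A\ge1$.
\end{lemma}

\begin{proof}
We define a real number $t_a$ for each dyadic rational $a$, with $t_{a+1}=t_a+1$. Choose $t_0<t_{1/2}<t_0+1$ with $h(t_0)\ne h(t_{1/2})$. Suppose that $J_I:=[t_{a_I},t_{b_I}]$ is defined and that $h$ takes distinct values at its ends. Let $t_{m_I}$ be a maximum point on $J_I$ of
\[
f_I(t):=\min\{d_\infty(h(t),h(t_{a_I})),\,d_\infty(h(t),h(t_{b_I}))\}.
\]
The two distances are equal at some $t\in J_I$, so $\max f_I\ge\frac12d_\infty(h(t_{a_I}),h(t_{b_I}))$. Thus $t_{m_I}$ is interior to $J_I$, the construction continues, and for some $c>0$
\begin{equation}\label{apart}
d_\infty(h(t_{a_I}),h(t_{b_I}))\ge c\,2^{-k(I)}\quad\text{for all } I.
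\end{equation}

We claim that the diameter of $h(J_I)$ tends to $0$ as $k(I)\to\infty$. Otherwise, by K\"onig's lemma, it stays bounded below along a nested sequence of arcs containing one arc of each generation. Along this sequence the left ends of the $J_I$ converge, and so do the right ends. Since $t_{m_I}$ is an end of the next interval, its distance to the set $\{t_{a_I},t_{b_I}\}$ tends to $0$. Hence $\max f_I=f_I(t_{m_I})\to0$. But the connected set $h(J_I)$ is covered by two closed balls of radius $\max f_I$, so its diameter is at most $4\max f_I$. This proves the claim.

Set $\kappa(t):=\sup\{a:t_a\le t\}$. Then $\kappa$ is nondecreasing and $\kappa(t_a)=a$. It has dense range, so it is a monotone map. For every $k$, each fiber of $\kappa$ lies in the union of two adjacent intervals $J_I$ of generation $k$ (modulo $\Z$). By the claim, $h$ is constant on the fibers. Hence $h=g\circ\kappa$ with $g$ continuous, and $g$ is admissible by \eqref{apart}.

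By \eqref{apart} again, each side of $T_I$ contains a point within distance $R:=Ck(I)$ of $o$, with $C$ independent of $I$. The three sides have no common vertex, so two of these points, say $q$ and $q'$, lie on rays pointing to different vertices. For a marked point $w$ of $T_I$, Lemma \ref{triangle}(2) gives $d(q,w)\le d(q,q')+3$, and so $d(o,w)\le3R+3$. For $k(I)\ge2$, the number $|s_I|$ is the distance between a marked point of $T_I$ and one of $T_{\hat I}$. The bound on the shears follows.
\end{proof}

\section{Harmonic maps and quasiconformal maps}\label{preli}

We state here the analytic results on which the proof depends.

\subsection{Harmonic maps} A continuous map from a Riemann surface to $X$ is {\sl harmonic} if it locally minimizes the energy of Korevaar and Schoen \cite{KS}. This notion is conformally invariant. For a Hadamard manifold $X$ it agrees with the usual one, and harmonic maps are then smooth. Constant maps are harmonic. So is $\gamma\circ f$, if $\gamma$ is a geodesic line and $f$ is a harmonic function, because the nearest point projection onto $\gamma$ is $1$-Lipschitz.

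\begin{itemize}
\item[(H1)] If $W$ is a relatively compact domain with nonempty smooth boundary, then every Lipschitz map $\partial W\to X$ has a continuous extension to $\overline W$ which is harmonic in $W$ (\cite{KS,Se}).
\item[(H2)] If $u,u'$ are harmonic, then $d(u,u')$ is subharmonic. So is $f\circ u$ for every convex Lipschitz function $f$ on $X$ (\cite{KS,Fu}).
\item[(H3)] There is an absolute constant $c_1$ such that every harmonic map $\D\to X$ with image in a ball of radius $R$ is $c_1R$-Lipschitz on $\{|z|\le1/2\}$, for the Euclidean distance (\cite{KS,ZZZ}).
\end{itemize}

Since $X$ is proper, (H3) shows that a locally uniformly bounded sequence of harmonic maps has a locally uniformly convergent subsequence. The limit is harmonic, as one sees by comparing, through (H2), with the solution given by (H1) on a small disc.

\subsection{Convex neighborhoods} We use the following theorem of Anderson \cite{And}. If $X$ is a pinched Hadamard manifold and $\xi\in\partial X$, then there are closed convex sets $Y\subset X$, with $d(o,Y)$ arbitrarily large, whose closures in $\overline X$ are neighborhoods of $\xi$. This fails without the lower curvature bound \cite{Anc}, which is why that bound is assumed in Theorem \ref{main-intro}(3).

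\subsection{Quasiconformal maps} For the next facts see \cite{Ah,AB}. Let $\nu$ be a measurable function on $\D$ with $\|\nu\|_\infty\le k_0<1$. There is a unique homeomorphism $q^\nu$ of $\overline\D$ fixing $0$ and $1$ which is quasiconformal in $\D$ with Beltrami coefficient $\nu$. For fixed $k_0$ these maps form a compact family in the uniform topology. If $\|\nu_j\|_\infty\le k_0$ and $\nu_j\to\nu$ almost everywhere, then $q^{\nu_j}\to q^\nu$ uniformly on $\overline\D$. If $\Xi$ is a quasiconformal homeomorphism from $\D$ onto a Riemann surface, with Beltrami coefficient $\nu$, then $\Xi\circ(q^\nu)^{-1}$ is conformal. Finally, points and $C^1$ arcs are removable for quasiconformal homeomorphisms.

\section{Harmonic maps of strip surfaces}\label{strips}

We now define the flat surfaces mentioned in the introduction, and prove that their collapsing maps lie at bounded distance from harmonic maps.

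\begin{definition}\label{surface}
Let $s_I$ and $y_I$ be real numbers indexed by the dyadic arcs, with $y_I>y_{\hat I}$, where we put $y_{\hat I}:=0$ if $k(I)=1$. Take disjoint copies of the Euclidean strips
\[
S_I:=\R\times[y_{\hat I},y_I].
\]
Glue $(x,0)\in S_{I_1}$ to $(-x,0)\in S_{I_2}$ for all $x\in\R$. For every $I$ and every $x\ge0$ glue
\begin{align*}
(s_I-x,y_I)\in S_I\quad&\text{to}\quad(-x,y_I)\in S_{I'},\\
(s_I+x,y_I)\in S_I\quad&\text{to}\quad(x,y_I)\in S_{I''},\\
(x,y_I)\in S_{I'}\quad&\text{to}\quad(-x,y_I)\in S_{I''}.
\end{align*}
The result $\Sigma$ is the {\sl strip surface} with {\sl shears} $s_I$ and {\sl heights} $y_I-y_{\hat I}$.
\end{definition}

The last three identifications produce three rays, which we call {\sl seams}, issuing from a point $P_I$. The surface $\Sigma$ is flat except at the points $P_I$, which are cone points of angle $3\pi$. The coordinates $y+ix$ make it a Riemann surface. If all heights exceed $2L>0$, then $\Sigma$ is complete, and the closed balls $\overline B(P_I,L)$ form a disjoint, locally finite family. Each of them is a union of three Euclidean half-discs.

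In the rest of this section the $s_I$ are the shears of an admissible loop $g$. The {\sl collapsing map} $v:\Sigma\to X$ is given by
\[
v(x,y):=\gamma_I(x)\quad\text{on } S_I .
\]
It is multivalued on the seams, and only there. By Lemma \ref{triangle}(1), its two values at the point of a seam with parameter $x$ are at distance at most $e^{-x}$. For a continuous map $u$ from a subset of $\Sigma$ to $X$, let $D_u(z)$ be the largest distance from $u(z)$ to a value of $v$ at $z$. The function $D_u$ is upper semicontinuous.

The first lemma says that a large maximum of $D_u$ cannot be approached near a cone point.

\begin{lemma}\label{cone}
There is an absolute constant $L\ge20$ with the following property. Suppose that all heights exceed $2L$. Let $P$ be a cone point, let $m\ge4L$, and let $u$ be a harmonic map on $B(P,L)$ with $D_u\le m$. Then $D_u<m-1$ on $B(P,12)$.
\end{lemma}

\begin{proof}
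Let $P=P_I$ and let $w$ be a marked point of $T_I$. The values of $v$ at $z\in B(P,L)$ are within $d(z,P)+1$ of $w$. Hence $d(u,w)\le2m$ on $B(P,L)$. This ball has a conformal coordinate $\zeta\in\D$ with $|\zeta|=(d(\cdot,P)/L)^{2/3}$. By (H3) there is an absolute constant $\epsilon\in(0,1)$ such that, with $R:=\epsilon L$, the set $u(\overline B(P,R))$ has diameter at most $m/4$. We take $L$ so large that $R>12$.

Suppose that $D_u(z_1)\ge m-1$ for some $z_1\in B(P,12)$, and put $p:=u(z_1)$. Then
\begin{equation}\label{far}
d(p,w)\ge m-14 .
\end{equation}
Let $z\in\partial B(P,R)$ and let $q$ be a value of $v$ at $z$. We have
\[
(p|u(z))_w\ge m-14-\frac m4\ge\frac m2\ge R+1\ge(u(z)|q)_w .
\]
So \eqref{hyp} gives
\begin{equation}\label{transfer}
(u(z)|q)_w\le(p|q)_w+c_0 .
\end{equation}

Divide the circle $\partial B(P,R)$ into three arcs of angle $\pi$, each centered on a seam. On each arc let $\vartheta\in[-\pi/2,\pi/2]$ be the angle from the seam. Each arc corresponds to one vertex of $T_I$: the value $q$ lies on a ray pointing to that vertex, and has parameter $R\cos\vartheta$. By Lemma \ref{triangle}(2) and \eqref{hyp}, the inequality $(p|q)_w>3+c_0$ occurs on at most one of the arcs. On the other two, \eqref{transfer} yields
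\begin{align*}
d(u(z),w)&=d(u(z),q)-d(q,w)+2(u(z)|q)_w\\
&\le m-R\cos\vartheta+7+4c_0 .
\end{align*}
On the remaining arc we have $d(u(z),w)\le m+R\cos\vartheta+1$.

Thus $d(u,w)\le m+7+4c_0+R\chi$ on the circle, where $\chi=\cos\vartheta$ on one arc and $\chi=-\cos\vartheta$ on the other two. We have $|\chi|\le1$, and the mean of $\chi$ is $-2/(3\pi)$. In the conformal coordinate of $B(P,R)$, the point $z_1$ has modulus at most $(12/R)^{2/3}$. So, if $R$ exceeds an absolute constant, the Poisson integral of $\chi$ at $z_1$ is at most $-1/10$. Since $d(u,w)$ is subharmonic, we get
\[
d(p,w)\le m+7+4c_0-R/10 .
\]
For $L$ large this contradicts \eqref{far}.
\end{proof}

From now on $L$ is the constant of Lemma \ref{cone}.

\begin{proposition}\label{shadow}
Let $g$ be an admissible loop. Let $\Sigma$ be a strip surface with the shears of $g$ and with all heights larger than $2L$. Then there is a harmonic map $u:\Sigma\to X$ with $D_u\le4L$.
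\end{proposition}

\begin{proof}
Let $W\Subset\Sigma$ be a smoothly bounded domain whose boundary misses all the balls $\overline B(P_I,L)$. Such domains exhaust $\Sigma$. Cut $\partial W$ into arcs so short that the values of $v$ on each of them form a set of diameter at most $2$. Choose a value of $v$ at each cutting point and interpolate by geodesic segments. Since balls in $X$ are convex, this gives a Lipschitz map $\psi:\partial W\to X$ with $D_\psi\le2$. Let $u$ be its harmonic extension to $W$, given by (H1). It suffices to prove that
\[
m:=\max_{\overline W}D_u<4L .
\]
Indeed, as $W$ exhausts $\Sigma$, a subsequence of these maps then converges to the required one.

Suppose that $m\ge4L$. Let $\delta(z)$ be the distance from $z$ to the set of cone points. Put $D:=\max\{D_u,3\}$ on $\overline W$ and $D:=3$ elsewhere, and consider
\[
\Psi:=D+e^{-\delta/2}.
\]
This function is upper semicontinuous and is at most $4$ outside $W$. So it attains its maximum over $\Sigma$ at a point $z_0\in W$, and $D(z_0)=D_u(z_0)\ge m-1$. Every ball $B(P_I,L)$ which meets $W$ is contained in $W$. Hence Lemma \ref{cone} shows that $\delta_0:=\delta(z_0)\ge12$.

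Choose $I$ such that $z_0=(x_0,y_0)\in S_I$ and $D(z_0)=d(u(z_0),\gamma_I(x_0))$. The closed ball $B:=\overline B(z_0,1)$ is a Euclidean disc which meets at most one seam. The coordinate $x$ of $S_I$ extends to $B$ as an affine function, and $\hat v:=\gamma_I\circ x$ is harmonic. If $z\in B$ lies on or beyond the seam, then $\hat v(z)$ and each value of $v$ at $z$ are values of $v$ at the orthogonal projection of $z$ to the seam. This projection lies in $B$, so its parameter on the seam is at least $\delta_0-1$. Therefore, at every point of $B$, all values of $v$ are within $e^{1-\delta_0}$ of $\hat v$.

Define $\phi:=\max\{d(u,\hat v),3\}$ on $B\cap\overline W$, and $\phi:=3$ on the rest of $B$. On $B\cap\partial W$ we have $d(u,\hat v)<3$. So $\phi$ is continuous, and it is subharmonic by (H2). Moreover $\phi(z_0)=D(z_0)$ and $\phi\le D+e^{1-\delta_0}$. Writing $\mathcal M$ for the mean over $\partial B$, we obtain
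\begin{equation}\label{mean1}
\mathcal M(D)\ge D(z_0)-e^{1-\delta_0}.
\end{equation}

The exponential map at $z_0$ is defined and $1$-Lipschitz on the closed Euclidean disc of radius $\delta_0$, and it sends some boundary point of that disc to a cone point. Let $r$ be the Euclidean distance to this boundary point. Then $\delta\le r$ on $B$, with equality at $z_0$. On $B$ we also have
\[
\Delta e^{-r/2}=\Big(\frac14-\frac1{2r}\Big)e^{-r/2}\ge\frac18e^{-(\delta_0+1)/2}.
\]
Consequently
\begin{equation}\label{mean2}
\mathcal M(e^{-\delta/2})\ge\mathcal M(e^{-r/2})\ge e^{-\delta_0/2}+\frac1{32}e^{-(\delta_0+1)/2}.
\end{equation}
Since $\delta_0\ge12$, the last term is larger than $e^{1-\delta_0}$. Adding \eqref{mean1} and \eqref{mean2} gives $\mathcal M(\Psi)>\Psi(z_0)$, which contradicts the choice of $z_0$.
\end{proof}

\section{Uniformization of strip surfaces}\label{conformal}

The target $X$ plays no role in this section. We fix $A\ge1$, shears with $|s_I|\le Ak(I)$, and a number $\rho_*$ such that
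\begin{equation}\label{rhostar}
\tfrac12e^{\rho_*+k}>2L+Ak\quad\text{for all }k\ge1 .
\end{equation}
Our aim is to choose the heights. We first show that a cylinder with a slowly varying metric is uniformly quasiconformal to a strip surface.

\begin{lemma}\label{model}
Let $\omega(\rho,\theta)$ be a positive, continuous, piecewise smooth function on $\R\times\T$. Suppose that $\omega=1$ for $\rho\le\rho_*$, that $\omega\to0$ as $\rho\to+\infty$, and that
\begin{equation}\label{slow}
-\tfrac13\le\partial_\rho\log\omega\le0,\qquad|\partial_\theta\omega|\le1 .
\end{equation}
Let $Z$ be the Riemann surface obtained from $(\R\times\T,\,d\rho^2+\omega^{-2}d\theta^2)$ by filling the puncture $\rho=-\infty$. Then there are a strip surface $\Sigma$, with shears $s_I$ and heights larger than $2L$, and a $K$-quasiconformal homeomorphism $\Xi:Z\to\Sigma$, where $K$ is an absolute constant, such that:
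\begin{enumerate}
\item if $\Xi(\rho,\theta)\in S_I$, then $\theta\in I$;
\item if $\rho\to+\infty$ while $\Xi(\rho,\theta)=(x,y)$ stays in a fixed strip $S_I$, then $|x|\to\infty$; moreover $\theta\to a_I$ if $x\to-\infty$, and $\theta\to b_I$ if $x\to+\infty$;
\item $\Xi(\rho,0)=(-e^\rho,0)\in S_{I_1}$;
\item for every $\rho'\in\R$, the Beltrami coefficient of $\Xi$ on $\{\rho<\rho'\}$ depends only on the restriction of $\omega$ to that set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho_I$ be the least $\rho$ with $\omega(\rho,m_I)=|I|$, and put $\rho_{\hat I}:=-\infty$ if $k(I)=1$. If $k(I)\ge2$, then $\omega(\rho_{\hat I},m_{\hat I})=2|I|$ and $|m_I-m_{\hat I}|=|I|/2$. Hence
\[
\tfrac32|I|\le\omega(\rho_{\hat I},m_I)\le\tfrac52|I| .
\]
By \eqref{slow} it follows that $\rho_I-\rho_{\hat I}\ge3\log\frac32>1$. In the same way $\rho_I>\rho_*+1$ if $k(I)=1$. Thus $\rho_I>\rho_*+k(I)$ for all $I$, and the rectangles $R_I:=[\rho_{\hat I},\rho_I]\times I$ form a locally finite tiling of the cylinder. Also, by \eqref{slow},
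\begin{equation}\label{mesh}
\tfrac12|I|\le\omega\le3|I|\quad\text{on }R_I .
\end{equation}
Set $y_I:=e^{\rho_I}$. By \eqref{rhostar}, the height of $S_I$ exceeds $2L+Ak(I)$. Let $\Sigma$ be the strip surface with these heights and shears $s_I$. Let $\Sigma_0$ be the one with the same heights and zero shears. We begin by mapping $Z$ onto $\Sigma_0$.

For a dyadic point $a\in\T$ put $\rho_a:=\rho_I$ if $a=m_I$, and $\rho_a:=-\infty$ if $a\in\{0,1/2\}$. Put $y_a:=e^{\rho_a}$. The arcs with left end $a$ form a decreasing chain. In $\Sigma_0$, the left halves of their strips fit together into a quadrant
\[
Q_a^+=\{x\le0,\ y\ge y_a\}.
\]
Likewise the arcs with right end $a$ give a quadrant $Q_a^-=\{x\ge0,\ y\ge y_a\}$. These quadrants tile $\Sigma_0$. The quadrants $Q_a^+$ and $Q_a^-$ are glued along $\{y=y_a\}$ by $x\mapsto-x$. The quadrants $Q_{a_I}^+$ and $Q_{b_I}^-$ are glued along the segment $\{x=0\}$ of $S_I$.

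We cut the cylinder in the same pattern. Define $c_I:[\rho_{\hat I},\rho_I]\to I$ as follows. If $k(I)=1$, then $c_I\equiv m_I$. Otherwise $c_I$ moves at constant speed from $m_{\hat I}$ to $m_I$ during the interval $[\rho_{\hat I},\rho_{\hat I}+1]$, and then stays at $m_I$. The graph of $c_I$ divides $R_I$ into a left and a right part. The left parts of the rectangles with $a_I=a$ fit together into a region
\[
U_a^+=\{\rho\ge\rho_a,\ a\le\theta\le a+\ell(\rho)\},
\]
where $\ell(\rho)=c_I(\rho)-a$ for $\rho\in[\rho_{\hat I},\rho_I]$. The function $\ell$ is continuous, positive for $\rho>\rho_a$, and tends to $0$ as $\rho\to+\infty$. It vanishes at $\rho_a$ if $\rho_a$ is finite. With $\lambda:=(\theta-a)/\ell(\rho)\in[0,1]$ and $E:=e^\rho-y_a$, the formula
\begin{equation}\label{formula}
(x,y)=\big(-(1-\lambda)E,\ y_a+\lambda E\big)
\end{equation}
defines a homeomorphism $U_a^+\to Q_a^+$. Symmetrically, the right parts of the rectangles with $b_I=a$ form a region $U_a^-$, which we map onto $Q_a^-$.

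On the line $\theta=a$ the two maps take the values $(\mp E,y_a)$, which are identified in $\Sigma_0$. On the graph of $c_I$ both adjacent maps take the value $(0,e^\rho)\in S_I$. So the two tilings are glued in the same way, and we obtain an orientation preserving homeomorphism $\Xi_0:Z\to\Sigma_0$. It sends the puncture to $(0,0)\in S_{I_1}$, and it satisfies
\begin{equation}\label{radius}
|x|+y=e^\rho .
\end{equation}

We estimate the distortion on $U_a^+\cap R_I$, where $a_I=a$. The sign $\asymp$ denotes comparison up to absolute factors. Let $f:=\min\{1,\rho-\rho_a\}$. Then $E\asymp e^\rho f$, $\ell\asymp|I|f$ and $|\ell'|\le|I|/2$. Since $d\theta=\ell\,d\lambda+\lambda\ell'\,d\rho$, we get from \eqref{mesh}
\[
d\rho^2+\omega^{-2}d\theta^2\asymp d\rho^2+f^2d\lambda^2 .
\]
On the other hand $dx=-(1-\lambda)dE+E\,d\lambda$ and $dy=\lambda\,dE+E\,d\lambda$. Therefore
\[
dx^2+dy^2\asymp dE^2+E^2d\lambda^2\asymp e^{2\rho}(d\rho^2+f^2d\lambda^2).
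\]
The same holds on the regions $U_a^-$. So $\Xi_0$ has absolutely bounded dilatation off the puncture and a locally finite family of arcs. It is therefore quasiconformal with an absolute constant.

Next define $\Sigma_0\to\Sigma$ on each strip $S_I$ by
\begin{equation}\label{shear}
(x,y)\mapsto\Big(x+s_I\min\Big\{1,\frac{y-y_{\hat I}}{Ak(I)}\Big\},\ y\Big).
\end{equation}
This map is the identity on the bottom of $S_I$ and the translation by $s_I$ on its top, so it respects the gluings. Its dilatation is absolutely bounded because $|s_I|\le Ak(I)$. Let $\Xi$ be $\Xi_0$ followed by \eqref{shear}.

It suffices to check (1)--(3) for $\Xi_0$. If $\Xi_0(\rho,\theta)$ lies in the left half of $S_I$, then $(\rho,\theta)\in U_{a_I}^+$, and $\rho\ge\rho_{\hat I}$ by \eqref{radius}. Hence $0\le\theta-a_I\le\ell(\rho)\le|I|$. The right half is symmetric. Together with \eqref{radius} this gives (1) and (2), while (3) is a case of \eqref{formula}. Finally, on $\{\rho<\rho'\}$ the formulas \eqref{formula} and \eqref{shear} involve only those numbers $\rho_I$ which are smaller than $\rho'$. This gives (4).
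\end{proof}

The second lemma provides orthogonal coordinates which change the parametrization of the circle across a given collar.

\begin{lemma}\label{collar}
Consider the cylinder $[p,p']\times\T$ with the flat metric $d\sigma^2+dt^2$. Let $\alpha,\alpha^*$ be monotone maps, with $\alpha$ a smooth diffeomorphism, and let $N\ge1$ be an integer. Then there is an orientation preserving diffeomorphism $(\sigma,t)\mapsto(\tau,\theta)$ of the cylinder onto itself such that:
\begin{enumerate}
\item $\nabla\tau$ and $\nabla\theta$ are orthogonal;
\item near both boundary circles, $\tau=\sigma$ and $\theta$ does not depend on $\sigma$;
\item a lift of $\theta$ satisfies $\theta(p,\cdot)=\alpha$, $|\theta(p',\cdot)-\alpha^*|\le1/N$, and
\[
\min\{\alpha(t),\alpha^*(t)\}-\tfrac1N\le\theta(\sigma,t)\le\max\{\alpha(t),\alpha^*(t)\}+\tfrac1N .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in\Z$ choose $t_i,t_i^*$ with $\alpha(t_i)=\alpha^*(t_i^*)=i/N$ and $t_{i+N}^*=t_i^*+1$. Both sequences are strictly increasing. Let $\chi:[p,p']\to[0,1]$ be smooth, equal to $0$ near $p$ and to $1$ near $p'$. The graphs of the functions
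\[
f_i(\sigma):=(1-\chi(\sigma))t_i+\chi(\sigma)t_i^*
\]
are pairwise disjoint. Let $b$ be a smooth function supported in $[-1,1]$, with $b(0)=0$ and $b'(0)=1$. For small $\eta>0$ put
\[
\tau(\sigma,t):=\sigma+\eta\sum_{i\in\Z}\frac{f_i'(\sigma)}{1+f_i'(\sigma)^2}\;b\Big(\frac{t-f_i(\sigma)}\eta\Big).
\]
This function is $1$-periodic in $t$, it equals $\sigma$ near the boundary, and the terms of the sum have disjoint supports. On the support of the $i$-th term we have $(\partial_\sigma+f_i'\partial_t)\tau=1+O(\eta)$. So $\tau$ has no critical points if $\eta$ is small. On the graph of $f_i$,
\[
\nabla\tau=\frac{(1,f_i')}{1+(f_i')^2},
\]
so this graph is a gradient line of $\tau$.

Every gradient line of $\tau$ runs from $\{\sigma=p\}$ to $\{\sigma=p'\}$. Let $\theta$ be constant on the gradient lines, with $\theta(p,\cdot)=\alpha$. Then $(\tau,\theta)$ is a diffeomorphism satisfying (1) and (2), and $\theta=i/N$ on the graph of $f_i$.

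If $f_i(\sigma)\le t\le f_{i+1}(\sigma)$, then $i/N\le\theta(\sigma,t)\le(i+1)/N$. In that case $t\ge\min\{t_i,t_i^*\}$ and $t\le\max\{t_{i+1},t_{i+1}^*\}$, so that
\[
\max\{\alpha(t),\alpha^*(t)\}\ge\frac iN,\qquad\min\{\alpha(t),\alpha^*(t)\}\le\frac{i+1}N .
\]
If moreover $\sigma=p'$, then $i/N\le\alpha^*(t)\le(i+1)/N$. This proves (3).
\end{proof}

We now combine the two lemmas. Straightening $\Xi$ to a conformal map changes the boundary correspondence. We compensate for this along the way, using property (4) of Lemma \ref{model}.

\begin{proposition}\label{uniformize}
Let $\kappa$ be a monotone map. There are a strip surface $\Sigma$, with shears $s_I$ and heights larger than $2L$, and a biholomorphism $\Phi:\D\to\Sigma$ with the following property. If $z_n\to e^{2\pi it}$ and $\Phi(z_n)=(x_n,y_n)\in S_{J_n}$, then, along a subsequence,
\begin{enumerate}
\item either the arcs $J_n$ shrink to the point $\kappa(t)$,
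\item or $J_n=I$ is fixed, $x_n\to-\infty$ and $a_I=\kappa(t)$ in $\T$,
\item or $J_n=I$ is fixed, $x_n\to+\infty$ and $b_I=\kappa(t)$ in $\T$.
\end{enumerate}
Moreover, there are absolute constants $r_j<1$, $j\ge1$, such that, given any real numbers $N_j$, we can also require each set $\Phi(\{|z|\le r_j\})$ to contain a point $(x,0)\in S_{I_1}$ with $|x|\ge N_j$.
\end{proposition}

\begin{proof}
Write $z=e^{2\pi(\sigma+it)}$ on $\D\setminus\{0\}$. For $j\ge1$ let $p_j:=-2^{-j}$ and $\mathcal A_j:=\{p_j\le\sigma\le p_{j+1}\}$. We first describe a construction which works for any sequence of monotone maps $\alpha_1^*,\alpha_2^*,\dots$, and then we choose this sequence.

On $\{\sigma\le p_1\}$ put $(\tau,\theta):=(\sigma,t)$. Extend $(\tau,\theta)$ successively to each $\mathcal A_j$ by Lemma \ref{collar}, applied with
\[
\alpha=\alpha_j:=\theta(p_j,\cdot),\qquad\alpha^*=\alpha_j^*,\qquad N=j .
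\]
We get smooth orthogonal coordinates on $\D\setminus\{0\}$. In them the conformal structure is given by $d\tau^2+\beta^2d\theta^2$, where $\beta(\tau,\theta)$ is smooth and positive, and $\beta=1$ for $\tau\le p_1$.

Once the coordinates on $\mathcal A_j$ are fixed, choose $C_j\ge1$ such that
\[
|\partial_\tau\log\beta|\le C_j,\qquad|\partial_\theta(1/\beta)|\le C_j,\qquad j/\beta\le C_j\quad\text{on }\mathcal A_j .
\]
Then choose $\epsilon_j>0$ such that $\epsilon_j(C_j+2^{j+1})\le1/6$ and, if $j\ge2$, also $\epsilon_j\le\epsilon_{j-1}e^{-C_{j-1}}$. Define a positive continuous function $\mu$ on $(-\infty,0)$ by
\[
\mu(\tau):=\begin{cases}\min\{1,\ \epsilon_1+(p_1-\tau)/6\}&\text{if }\tau\le p_1,\\ e^{-C_j(\tau-p_j)}\Lambda_j(\tau)&\text{if }p_j\le\tau\le p_{j+1},\end{cases}
\]
where $\Lambda_j$ is the affine function for which $\mu(p_j)=\epsilon_j$ and $\mu(p_{j+1})=\epsilon_{j+1}$. We have $0<\Lambda_j\le\epsilon_j$ and $-2^{j+1}\epsilon_j\le\Lambda_j'\le0$ on $[p_j,p_{j+1}]$. Hence
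\begin{equation}\label{mu}
-\tfrac16\le\mu'\le-C_j\mu\quad\text{on }(p_j,p_{j+1}),
\end{equation}
and in particular $C_j\mu\le1/6$ there. Set
\[
\rho(\tau):=\rho_*+\int_{-7}^\tau\frac{d\tau'}{\mu(\tau')},\qquad\omega:=\frac\mu\beta .
\]
Then $d\tau^2+\beta^2d\theta^2=\mu^2(d\rho^2+\omega^{-2}d\theta^2)$, and $\omega=1$ for $\rho\le\rho_*$. Since
\[
\partial_\rho\log\omega=\mu'-\mu\,\partial_\tau\log\beta,\qquad\partial_\theta\omega=\mu\,\partial_\theta(1/\beta),
\]
the inequalities \eqref{slow} follow from \eqref{mu} on each $\mathcal A_j$, and they are clear for $\tau\le p_1$. On $\mathcal A_j$ we have $\omega\le1/(6j)$. So $\omega\to0$ as $\tau\to0$, and by \eqref{slow} this forces $\rho\to+\infty$.

Thus $(\rho,\theta)$ identifies $\D$ conformally with a surface $Z$ as in Lemma \ref{model}. We obtain a strip surface $\Sigma$ and a $K$-quasiconformal homeomorphism $\Xi:\D\to\Sigma$. Let $\nu$ be its Beltrami coefficient.

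The restrictions of $\rho,\theta,\omega$ to $\{\sigma<p_j\}$ are determined by the first $j$ steps, that is, by the choices made up to and including that of $\epsilon_j$. These steps involve only $\alpha_1^*,\dots,\alpha_j^*$. By Lemma \ref{model}(4), the function
\[
\nu_j:=\nu\cdot\mathbf 1_{\{\sigma<p_j\}}
\]
is therefore known after step $j$, whatever is chosen later. Let $\hat q_j:\R\to\R$ be the lift of $q^{\nu_j}|_{\partial\D}$ which fixes $0$. We may then define, recursively,
\[
\alpha_1^*:=\kappa,\qquad\alpha_{j+1}^*:=\kappa\circ\hat q_j .
\]

With this choice, let $q:=q^\nu$, let $\hat q$ be the corresponding lift, and put $\Phi:=\Xi\circ q^{-1}$. This is a biholomorphism from $\D$ onto $\Sigma$. The functions $\nu_j$ converge to $\nu$ pointwise and are bounded by $(K-1)/(K+1)$. So $\hat q_j\to\hat q$ uniformly, and hence $\alpha_j^*\to\kappa\circ\hat q$ uniformly. By Lemma \ref{collar}(3), first $\alpha_j\to\kappa\circ\hat q$ uniformly, and then $\theta(\sigma,\cdot)\to\kappa\circ\hat q$ uniformly as $\sigma\to0$. Therefore, if $z_n\to e^{2\pi it}$,
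\[
\rho(q^{-1}(z_n))\to+\infty,\qquad\theta(q^{-1}(z_n))\to\kappa(t).
\]
Along a subsequence, either $k(J_n)\to\infty$ or $J_n$ is constant. In the first case Lemma \ref{model}(1) gives alternative (1). In the second, Lemma \ref{model}(2) gives (2) or (3) along a further subsequence.

For the last assertion, the compactness of normalized $K$-quasiconformal maps gives absolute constants $r_j<1$ with $|q|\le r_j$ on $\{\sigma=p_{j+1}\}$. Since $C_j\mu\le1/6$ on $(p_j,p_{j+1})$, we have $\rho(p_{j+1})\ge\rho_*+2^{-j}C_j$. We are free to take $C_j$ as large as we wish, so Lemma \ref{model}(3) provides the required points.
\end{proof}

\section{Harmonic extension of continuous maps}\label{final}

We treat the disc first. The general case is then obtained by joining the solutions attached to the various ends.

\begin{theorem}\label{main}
Let $X$ be a proper $\CAT(-1)$ space and let $h:\partial\D\to\partial X$ be continuous and nonconstant. Then there are infinitely many harmonic maps $\D\to X$, no two at bounded distance from each other, which extend continuously to $\overline\D$ with boundary value $h$.
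\end{theorem}

\begin{proof}
Write $h=g\circ\kappa$ as in Lemma \ref{inscribe}. Apply Proposition \ref{uniformize} to $\kappa$ and to the shears of $g$, obtaining $\Phi:\D\to\Sigma$. By Proposition \ref{shadow} and conformal invariance, there is a harmonic map $u:\D\to X$ within distance $4L$ of $v\circ\Phi$.

Let $z_n\to e^{2\pi it}$, write $\Phi(z_n)=(x_n,y_n)\in S_{J_n}$, and pass to a subsequence as in Proposition \ref{uniformize}. In case (1), both ends of the lines $\gamma_{J_n}$ tend to $g(\kappa(t))$. In cases (2) and (3), the points $\gamma_I(x_n)$ tend to the end $g(\kappa(t))$ of $\gamma_I$. So in all cases $\gamma_{J_n}(x_n)\to h(t)$, and hence $u(z_n)\to h(t)$. Every sequence tending to $e^{2\pi it}$ has such a subsequence. Thus $u$ extends continuously with boundary value $h$.

By the last assertion of Proposition \ref{uniformize} we can arrange that
\[
\max_{|z|\le r_j}d(u(z),\gamma_{I_1}(0))\ge N_j-4L\quad\text{for all }j,
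\]
where the $N_j$ are arbitrary and the $r_j$ do not depend on them. Given finitely many solutions, a sufficiently fast growing sequence $(N_j)$ therefore yields a new one at unbounded distance from each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-intro}]
For some $r\in(0,1)$, the components of $\partial S$ have disjoint collars with conformal coordinates $r\le|z_i|\le1$. For $r<R<1$ let $W_R$ be the complement in $\overline S$ of the sets $\{|z_i|\ge R\}$.

Suppose that $h$ is nonconstant on each component. Theorem \ref{main} gives harmonic maps $u_i:\D\to X$ whose boundary values are those of $h$ on $\{|z_i|=1\}$. Let $c$ be a bound for all the functions $d(u_i,o)$ on $\{|z_i|\le\sqrt r\}$. For $R>\sqrt r$, let $u_R$ be a harmonic map on $W_R$ equal to $u_i$ on $\{|z_i|=R\}$, as given by (H1), and put
\[
m:=\max_i\max_{|z_i|=r}d(u_R,u_i).
\]
By (H2) and the maximum principle,
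\[
d(u_R,u_i)\le m\,\frac{\log|z_i|}{\log r}\quad\text{for }r\le|z_i|\le R .
\]
So $d(u_R,o)\le m/2+c$ on $\partial W_{\sqrt r}$, and hence on $W_{\sqrt r}$. It follows that $m\le m/2+2c$, that is, $m\le4c$. The maps $u_R$ are thus locally uniformly bounded. Along a sequence $R\to1$ they converge to a harmonic map $u:S\to X$ with $d(u,u_i)\le4c$ on the $i$-th collar. This proves (1). Letting $u_1$ run over the solutions of Theorem \ref{main} proves (2).

Now let $X$ be a pinched Hadamard manifold. Suppose that $u$ is a solution and that $h\equiv\xi$ on $\{|z_i|=1\}$. Let $c$ be a bound for $d(u,o)$ on $\{r\le|z_i|\le\sqrt r\}$. By Anderson's theorem there is a closed convex set $Y\subset X$, whose closure is a neighborhood of $\xi$, with $T:=d(o,Y)>3c$. The function $d(u,Y)$ is subharmonic, vanishes near $\{|z_i|=1\}$, and is at most $T+c$ on $\{|z_i|=r\}$. On $\{|z_i|=\sqrt r\}$ we obtain
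\[
T-c\le d(u,Y)\le\tfrac12(T+c).
\]
This contradicts $T>3c$ and proves (3).
\end{proof}

\begin{remark}\label{not-lipschitz}
Fast growth cannot be avoided in Theorem \ref{main}. Let $X$ be a pinched Hadamard manifold, and suppose that $h\equiv\xi$ on a nondegenerate closed arc $J\subset\partial\D$, which we may take to be short. Then no solution satisfies
\[
d(u(z),o)\le C\big(1-\log(1-|z|)\big).
\]
In particular, no solution is at bounded distance from a coarsely Lipschitz map of $\HH^2$.

To see this, take $Y$ and $T$ as in the last proof. Let $V$ be the circular sector over $J$, and let $\varpi$ be its harmonic measure at a point $z_0\in V$. The subharmonic function $d(u,Y)-T$ is continuous on $\overline V$, equals $-T$ on $J$, and has modulus at most $d(u,o)$. Hence
\[
-d(u(z_0),o)\le-T\varpi(J)+\int_{\partial V\setminus J}d(u,o)\,d\varpi .
\]
The growth bound would make the integral finite, which is impossible because $T$ is arbitrarily large.
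\end{remark}

\end{document}
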